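\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{defi}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sym}{\operatorname{Sym}}

\title{Integrability of homogeneous quartic potentials in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the real homogeneous quartic potentials on $\R^n$ which are integrable by rational first integrals, in the noncommutative sense. There is no restriction on $n$, no bound on the degree of the integrals and no genericity assumption. These potentials are the orthogonal sums of potentials of two kinds. The first kind comes from Jordan triple systems. The second is $32|x|^4+24|x|^2|y|^2+3|y|^4+F(y)$, where $F$ is any quartic form solving the eikonal equation $|\nabla F|^2=16|y|^6$. In particular, every isoparametric hypersurface with four principal curvatures, homogeneous or not, gives integrable potentials, and every Liouville integrable quartic form is on our list.
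\end{abstract}

\section{Integrability of quartic potentials}

This article is about the Hamiltonians
$$H=\tfrac12|p|^2+V(q),\qquad q\in\R^n,$$
where $V$ is a real homogeneous polynomial of degree four. They describe $n$ oscillators coupled by cubic forces, and they are the high energy limits of all quartic potentials. First integrals will be rational functions on the complex phase space $\C^{2n}$.

\begin{defi}
The potential $V$ is \emph{integrable} if the generic common level sets of its rational first integrals are isotropic.
\end{defi}

This is integrability in the noncommutative sense \cite{MF}, the usual notion for systems with large symmetry groups. It holds whenever $V$ is Liouville integrable, that is, has $n$ independent commuting rational integrals. Since $V$ is homogeneous, Ziglin's lemma \cite{Zi} shows that $n$ such integrals meromorphic near the origin are already enough. Integrability is unchanged by rotations and by multiplying $V$ by a nonzero constant.

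\begin{defi}\label{families}
A \emph{Jordan potential} is the sum of the fourth powers of the singular values on a simple positive Jordan triple system of rank at least $3$ \cite{Lo}. Apart from three exceptional systems, of dimensions $27$, $27$ and $54$, it is a multiple of $\operatorname{tr}(qq^*qq^*)$ on one of the following spaces:
\begin{itemize}
\item rectangular or Hermitian matrices over $\R$, $\C$ or $\mathbb H$;
\item complex symmetric, real or complex skew-symmetric, or quaternionic skew-Hermitian matrices.
\end{itemize}
An \emph{eikonal potential} is a polynomial
\begin{equation}\label{eik}
32|x|^4+24|x|^2|y|^2+3|y|^4+F(y),\qquad x\in\R^{n_1},\ y\in\R^{n_2},\quad n_1,n_2\ge0,
\end{equation}
where $F$ is a real quartic form with $|\nabla F|^2=16|y|^6$.
\end{defi}

\begin{thm}\label{main}
A real homogeneous quartic potential on $\R^n$ is integrable if and only if, for some orthogonal decomposition $q=q_1+\dots+q_k$, it equals $\sum c_jV_j(q_j)$, where the $c_j$ are real and each $V_j$ is a Jordan potential or an eikonal potential.
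\end{thm}

Solutions of the eikonal equation are abundant. If $P_1,\dots,P_m$ ($m\geq0$) are symmetric matrices with $P_iP_j+P_jP_i=2\delta_{ij}$, then the \emph{Clifford quartics}
\begin{equation}\label{cliff}
F(y)=\pm\Big(2\sum_{i=1}^m\langle P_iy,y\rangle^2-|y|^4\Big)
\end{equation}
are solutions. For $m\ge 2$ their regular levels on the sphere are the isoparametric hypersurfaces of Ferus, Karcher and M\"unzner \cite{FKM}, infinitely many of which are not homogeneous. We recall the list of all solutions in section 4.4.

Combot \cite{C1} studied the same question for trigonometric polynomial potentials, the periodic counterpart of polynomial ones. He proved that the real integrable ones separate, and listed the complex ones in dimensions $2$ and $3$. For polynomial potentials the classification programme is that of Maciejewski and Przybylska \cite{MP09}, which builds on the direct searches surveyed in \cite{Hi} and on the conditions of Morales and Ramis \cite{MR}. In degree four they treated $n=2$ \cite{MP05}. For larger $n$, Przybylska \cite{Pr} obtained finiteness results for generic potentials. Most potentials of Theorem \ref{main} are far from generic, since their Darboux points are not isolated.

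Part of the list is classical. For $n_1=n_2=1$, formula \eqref{eik} gives the potentials $1{:}12{:}16$ and $1{:}6{:}8$ of \cite{RDG}. Some three-dimensional cases were found in \cite{DG}. The Jordan potentials go back to Fordy, Wojciechowski and Marshall \cite{FWM}. To our knowledge, the completeness of the list for $n\ge3$, the link with the eikonal equation, and the integrability of \eqref{eik} for general $F$ are new. The theorem and the description of $F$ in section 4.4 give at once the following list.

\begin{cor}
Up to rotation and a constant factor, the integrable real quartic forms on $\R^3$ which are not orthogonal sums are
\begin{gather*}
|q|^4,\qquad (q_1^2+q_2^2)^2+6(q_1^2+q_2^2)q_3^2+q_3^4,\qquad 8q_1^4+6q_1^2(q_2^2+q_3^2)+q_2^4+q_3^4,\\
16|x|^4+12|x|^2|y|^2+|y|^4,\qquad 8|x|^4+6|x|^2|y|^2+|y|^4,\qquad (n_1,n_2)=(1,2)\text{ or }(2,1).
\end{gather*}
\end{cor}

Liouville integrability passes to the leading form of a potential, by the limit argument of \cite[section 2.1]{C1}. We therefore also obtain a test for nonhomogeneous potentials.

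\begin{cor}
If a real polynomial potential of degree four is Liouville integrable with rational integrals, then its leading form is one of the potentials of Theorem \ref{main}.
\end{cor}

The proof starts at a maximum of $|V|$ on the sphere, where only five Hessian eigenvalues are possible. The idea of combining such a point with higher variational equations is taken from Combot's work on planar potentials \cite{C2,C3}. As in \cite{C1}, our obstructions are integrals which fail to lie in a given function field. We organize them by a normal form, in the spirit of \cite{MRS,AMDW}. Section 2 derives these conditions. Section 3 solves them, and the eikonal equation and isoparametric geometry appear there. Section 4 proves that all the potentials obtained are integrable.

\section{Integrability conditions}

In sections 2 and 3, $V$ is an integrable real quartic form.

\subsection{Darboux points}

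\begin{lem}[cf.\ \cite{MP04}]\label{poly}
Every rational first integral is a quotient of polynomial first integrals.
\end{lem}

\begin{proof}
Write it as $f/g$ with $f,g$ coprime. Then $\dot f=cf$ and $\dot g=cg$ for a polynomial $c$. Comparing terms of highest degree in $p$, and then in $q$, shows that $c$ does not depend on $p$. So $g^*(q,p)=g(q,-p)$ satisfies $\dot g^*=-cg^*$, and $fg^*$, $gg^*$ are first integrals.
\end{proof}

A \emph{Darboux point} is a unit vector $d$ with $\nabla V(d)=2d$, so that $V(d)=1/2$. Its \emph{eigenvalues} are those of $\frac12\nabla^2V(d)$ on $d^\perp$. They are at most $1$ if $d$ is a local maximum of $V$ on the sphere. The line $\C d$ carries a trajectory $q=r(t)d$ of energy $1/2$, with phase curve
$$\Gamma:\quad v^2=1-r^4,\qquad v=\dot r,\qquad dt=dr/v .$$
Each eigenvalue $\lambda$ gives a normal variational equation
\begin{equation}\label{nve}
\ddot\varphi=-\ell r^2\varphi,\qquad \ell=2\lambda=s(s+1).
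\end{equation}

\begin{lem}\label{table}
The eigenvalues lie in a fixed discrete set. Those which are at most $1$ belong to $\{0,\frac7{72},\frac38,\frac{55}{72},1\}$, corresponding to $s=0,\frac16,\frac12,\frac56,1$.
\end{lem}

\begin{proof}
By \cite{MR}, the Zariski closure of the monodromy group of \eqref{nve} has abelian identity component only if $\lambda$ is $2j^2-j$, $\frac38+2j(j+1)$ or $-\frac18+\frac29(1+3j)^2$ with $j\in\mathbb Z$. We check that the usual proof of commutativity works for our definition.

Restrict the integrals to a transversal to $\Gamma$ in the level $H=1/2$. By homogeneity this level is generic. A maximal independent family $f_1,\dots,f_k$ therefore has isotropic level sets, which means that the matrix $(\{f_i,f_j\})$ has rank at most $2k-(2n-2)$. By Ziglin's lemma we may assume that the initial forms of the $f_i$ are independent. They satisfy the same rank condition and are invariant under the monodromy. So the Lie algebra of the closure consists of Hamiltonian vector fields tangent to isotropic manifolds, and it is abelian.
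\end{proof}

\subsection{Integration in algebraic function fields}

Let $\mathcal K$ be the algebraic closure of $\C(r)$. A form is \emph{exact} if it has a primitive in $\mathcal K$. We write $[\omega]$ for the class of $\omega$ in $\mathcal H=\mathcal K\,dr/d\mathcal K$, and $f\equiv g$ if $(f-g)\,dt$ is exact. Differentiating $r^{j+1}v$ gives
\begin{equation}\label{rec}
(j+1)r^j\equiv(j+3)r^{j+4},\qquad j\in\mathbb Z .
\end{equation}

For $s=\frac12$, put $\sigma=(1-v)/2$. Then \eqref{nve} has the solutions $\varphi_+=\sigma^{1/4}$ and $\varphi_-=(1-\sigma)^{1/4}$, and $r=\sqrt2\,\varphi_+\varphi_-$. Up to nonzero constants,
\begin{equation}\label{euler}
r^i\varphi_+^j\varphi_-^l\,dt=e\Big(\frac{1+i+j}4,\frac{1+i+l}4\Big),\qquad e(\alpha,\beta)=\sigma^{\alpha-1}(1-\sigma)^{\beta-1}d\sigma .
\end{equation}
We call $(\alpha,\beta)$ modulo $\mathbb Z^2$ the \emph{type} of this form. Thus $dt$ has type $(\frac14,\frac14)$ and $dt/r^2$ has type $(\frac34,\frac34)$.

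\begin{lem}\label{beta}
The form $e(\alpha,\beta)$ is exact if one of $\alpha,\beta$ is a positive integer and the other is not an integer. It is not exact if $\alpha,\beta\notin\mathbb Z$ and $\alpha+\beta\notin\mathbb Z_{\le0}$. Nonzero classes of different types are linearly independent.
\end{lem}

\begin{proof}
The first claim is clear. By taking traces, an algebraic primitive can be chosen in $\C(\sigma^\alpha(1-\sigma)^\beta,\sigma)$. The integral over Pochhammer's contour then vanishes. But this integral is a nonzero multiple of Euler's $B(\alpha,\beta)$, which proves the second claim. Forms of different types transform by different characters of the Galois group over $\C(\sigma)$.
\end{proof}

\begin{lem}\label{res}
Let $\varphi$ range over the solutions of \eqref{nve} for $s=\frac16$ or for $s=\frac56$, and let $\psi$ range over the solutions for $s=\frac12$. None of the functions
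$$r\varphi^2,\qquad r\varphi^3,\qquad r\varphi^2\psi,\qquad rv\varphi^3,\qquad (c_0+c_1r^4)\varphi^4\quad\text{with }(c_0,c_1)\ne0$$
is $\equiv0$ for all choices of the solutions.
\end{lem}

\begin{proof}
Give weight $1$ to $r,\varphi,\psi$, weight $2$ to their derivatives, and put $h=v^2+r^4$. After replacing $c_0$ by $c_0h$, the five functions $f$ have weights $w=3,4,4,6,8$.

Suppose that $f=\dot G$, where $G$ has coefficients in $\mathcal K$ and the same degrees as $f$ in $(\varphi,\dot\varphi)$ and $(\psi,\dot\psi)$. By taking traces, the coefficients can be chosen rational on $\Gamma$. They solve a linear differential system without singularities on the affine curve, so they are polynomials in $r,v$. Average over the symmetry which multiplies each variable by $i$ to the power of its weight. We can then write $G=\tilde G/h^j$, where $\tilde G$ is a polynomial of weight $w-1+4j$, and either $j=0$ or $h\nmid\tilde G$.

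If $j=0$, the weight is too small for $G$ to contain a monomial free of $\varphi$. The part of $G$ of highest degree in $\dot\varphi$ then gives a term of higher degree in $\dot G$ which cannot cancel. This is impossible, as $f$ does not contain $\dot\varphi$.

If $j\ge1$, then $\tilde G$ is a nonzero first integral along one of the curves $v=\pm ir^2$. There \eqref{nve} has the solutions $r^s$ and $r^{-1-s}$, which give linear first integrals of weights $2+s$ and $1-s$. So $w-1+4j$ is a sum of such numbers, one for each factor $\varphi$ or $\psi$ of $f$. This sum must be at least $w+3$, that is, $6,7,7,9,11$ respectively. The only sums this large are $\frac{17}2$ for $r\varphi^3$, $\frac{49}6$ for $r\varphi^2\psi$, and $\frac{34}3$ for the last function. None is an integer.
\end{proof}

We need one more computation. For a solution of \eqref{nve} put $E=\frac12(\dot\varphi^2+\ell r^2\varphi^2)$. Then
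\begin{equation}\label{twist}
\frac{E^2}{2v^2}\equiv\frac{\ell}{96}\big(1-(16\ell+3)r^4\big)\varphi^4 .
\end{equation}
Indeed, $\frac{d}{dt}(r/v)=2/v^2-1$ and $\dot E=\ell rv\varphi^2$. Integration by parts gives
$$\frac{2E^2}{v^2}\equiv E^2-2\ell r^2\varphi^2E=\tfrac14\big(\dot\varphi^4-2\ell r^2\varphi^2\dot\varphi^2-3\ell^2r^4\varphi^4\big).$$
Differentiating $\varphi\dot\varphi^3$, $r^2\varphi^3\dot\varphi$ and $rv\varphi^4$ gives
$$\dot\varphi^4\equiv3\ell r^2\varphi^2\dot\varphi^2,\qquad 3r^2\varphi^2\dot\varphi^2\equiv\ell r^4\varphi^4-2rv\varphi^3\dot\varphi,\qquad 4rv\varphi^3\dot\varphi\equiv(3r^4-1)\varphi^4,$$
and \eqref{twist} follows.

\subsection{A normal form along $\Gamma$}

For the rest of section 2, $d$ is a Darboux point whose eigenvalues are at most $1$. Let $\Sigma$ be the formal center manifold at $d$ of the gradient of $V$ on the sphere. It is tangent to the eigenspace of $1$, and the spherical gradient is tangent to it.

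Write $q=r\Theta(\theta)+\nu$. Here $\theta$ are geodesic coordinates on $\Sigma$, and $\nu$ is normal to $\Sigma$ in the sphere, expressed in an orthonormal frame. With $\eta$ conjugate to $\theta$,
\begin{equation}\label{fermi}
H=\tfrac12p_r^2+\tfrac12|p_\nu|^2+\tfrac12\big|(r-A_\nu)^{-1}(\eta-\mathcal N)\big|^2+V(r\Theta+\nu).
\end{equation}
In this formula $A_\nu$ is the shape operator, and $\mathcal N$ is bilinear in $(\nu,p_\nu)$ and given by the normal connection. The last term has no part linear in $\nu$.

Put $\mathcal E=H-\frac12p_r^2-\frac12r^4$. On the level $H=1/2$, we take $r$ as independent variable. The motion is then Hamiltonian, with Hamiltonian one-form
$$\Omega=\big(v-\sqrt{v^2-2\mathcal E}\big)dr=\Big(\mathcal E+\frac{\mathcal E^2}{2v^2}+\cdots\Big)dt .$$

Let $Z,Y,S_1,S_2$ be the eigenspaces of $0,\frac38,\frac7{72},\frac{55}{72}$, and let $z$ be the component of $\nu$ in $Z$. For the last three eigenvalues, all solutions of \eqref{nve} are algebraic (see section 2.5 for $S_1,S_2$). In each of these eigenspaces we substitute $\nu=a\varphi_1+b\varphi_2$, where $\varphi_1,\varphi_2$ is a basis of solutions. The new vectors $a,b$ are canonically conjugate up to a constant, and the corresponding quadratic term disappears. Sorted by degree in the transverse variables, $\Omega$ becomes
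$$\Omega=\Omega_2+\Omega_3+\cdots,\qquad \Omega_2=\tfrac12|p_z|^2\,dt+\tfrac12|\eta|^2\,\frac{dt}{r^2}.$$
Choose forms $\omega_1=dt$, $\omega_2=dt/r^2$, $\omega_3,\dots$ whose classes are a basis of $\mathcal H$.

\begin{lem}\label{nf}
A formal symplectic transformation with coefficients in $\mathcal K$ reduces $\Omega$ to $B=\sum_i\omega_iB_i$, where the $B_i$ are power series with constant coefficients. For any such reduction, $\{B_i,B_j\}=0$ for all $i,j$.
\end{lem}

\begin{proof}
Let $G$ be homogeneous of degree $D\ge3$, with coefficients in $\mathcal K$. The transformation generated by $G$ preserves the terms of lower degree, and it replaces $\Omega_D$ by
\begin{equation}\label{gauge}
\Omega_D+dG+\big(p_z\cdot\partial_zG+r^{-2}\eta\cdot\partial_\theta G\big)dt .
\end{equation}
The last term raises the degree in $(p_z,\eta)$. Order the monomials by total degree and then by degree in $(p_z,\eta)$. We can remove the exact part of each coefficient in turn, which gives $B$.

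A polynomial first integral becomes a series $f$ with $df+\sum\omega_i\{f,B_i\}=0$. The coefficient of a monomial in $\{f,B_i\}$ involves only earlier coefficients of $f$. Suppose that these are constant. Since the $[\omega_i]$ are independent, this coefficient vanishes for every $i$, and the next coefficient of $f$ is constant. Hence $\{f,B_i\}=0$. By Lemma \ref{poly}, the Hamiltonian fields of the $B_i$ are tangent to the level sets of all rational integrals. These are isotropic, so $\{B_i,B_j\}=0$.
\end{proof}

We write $B^{(D)}$ for the part of degree $D$. By \eqref{gauge}, the normal form of a homogeneous term agrees with its class modulo $(p_z,\eta)$. If the term is free of $\theta$, so is its normal form, and the two agree modulo $p_z$.

\subsection{The manifold of Darboux points}

\begin{prop}\label{bott}
The series $\Sigma$ converges, and it is the set of critical points of $V$ on the sphere near $d$.
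\end{prop}

\begin{proof}
Suppose that $V(\Theta(\theta))=\frac12+U_m(\theta)+\cdots$ with $U_m\neq0$ of degree $m$. Then $m\ge3$. Let $I$ be the ideal generated by $\eta,\nu,p_\nu$. By \eqref{fermi},
$$\Omega=\Omega^0+r^4U_m\,dt+(\text{degree}>m),\qquad\Omega^0\in I^2 .$$
The ideal $I^2$ is closed under Poisson brackets. So, up to degree $m$, $B$ is the sum of a series in $I^2$ and of a form $B'(\theta,\eta)$ of degree $m$. By \eqref{rec}, $B'=\frac13U_m\,dt$ modulo $\eta$. The part of degree $m$ of $\{B_1,B_2\}=0$ now gives $\eta\cdot\nabla U_m\in I^2$, which is absurd.

Thus $V$ is constant on $\Sigma$, and $\Sigma$ consists formally of critical points. Consider the points of the sphere near $d$ where the spherical gradient has no component along $Z\oplus Y\oplus S_1\oplus S_2$. By the implicit function theorem they form an analytic manifold. It contains all nearby critical points and has the same dimension as $\Sigma$, so its Taylor series is $\Sigma$.
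\end{proof}

By Lemma \ref{table} the eigenvalues are constant on $\Sigma$. So $Z,Y,S_1,S_2$ extend to subbundles of the normal bundle, and everything proved at $d$ holds at each point of $\Sigma$. Choose the frame adapted to these subbundles, and such that the connection of each one vanishes at $\theta=0$. Then
\begin{equation}\label{cubic}
\Omega_3=\big(r^{-3}\langle A_\nu\eta,\eta\rangle-r^{-2}\langle\eta,\mathcal N\rangle+rC(\nu)\big)dt .
\end{equation}
Here $C$ is a real cubic form, $\mathcal N$ only couples different subbundles, and $\theta$ does not occur.

For $j\ne1$, the cubic part of $\{B_1,B_j\}=0$ reads $p_z\cdot\partial_zB_j^{(3)}=0$. Its part linear in $p_z$ gives the following condition.
\begin{itemize}
\item[$(*)$] \emph{The coefficient in $\Omega_3$ of a monomial containing $z$ but not $p_z$ has its class in $\C[dt]$.}
\end{itemize}

\subsection{The eigenvalues $7/72$ and $55/72$}

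\begin{prop}\label{spor}
We have $S_1=S_2=0$.
\end{prop}

\begin{proof}
Suppose otherwise. Put $S=S_1$ if $S_1\ne0$, and $S=S_2$ if not. Let $\mathcal U_1,\mathcal U_2,\mathcal Y$ be the solution spaces of \eqref{nve} attached to $S_1,S_2,Y$, and let $\mathcal U$ be the one attached to $S$.

\emph{The Galois action.} The Galois group $\mathcal G$ of $\mathcal K$ over $\C(r^4)$ acts on $\mathcal H$, and it multiplies $r,v,dt$ by constants. In the variable $r^4$, equation \eqref{nve} is hypergeometric with exponent differences $\frac14,\frac12,\frac{2s+1}4$. By Schwarz's list, the elements of $\mathcal U$ are algebraic and $\mathcal G$ acts on $\mathbb P(\mathcal U)$ as the octahedral group. Hence $\Sym^2\mathcal U$ and $\Sym^3\mathcal U$ are irreducible, and there is no semi-invariant binary quartic.

The space $\Sym^2\mathcal U\otimes\mathcal Y$ is irreducible too. Indeed $\mathcal G$ acts irreducibly on $\mathcal Y$ through a $2$-group. The kernel of this action therefore still induces the tetrahedral group on $\mathbb P(\mathcal U)$, and it acts irreducibly on $\Sym^2\mathcal U$.

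Let $\tau\in\mathcal G$ act on Puiseux series at infinity by $r^\rho\mapsto e^{3\pi i\rho/2}r^\rho$, and put $\zeta=e^{i\pi/4}$. The exponents of \eqref{nve} at infinity are $s$ and $-1-s$. So $\tau$ acts as $\zeta$ on $\mathcal U_1$, as $\zeta^5$ on $\mathcal U_2$, and with eigenvalues $\zeta^3,\zeta^7$ on $\mathcal Y$. It multiplies $r$ and $dt$ by even powers of $\zeta$.

\emph{Cubic terms.} We show that $C(e,e,\cdot)=0$ for every real $e\in S$, where $C$ also denotes the trilinear form. By Lemma \ref{res} and irreducibility, the classes $[r\varphi^2dt]$ with $\varphi\in\mathcal U$ span a space of dimension $3$. So $(*)$ gives $C(e,e,Z)=0$.

Fix $\varphi\in\mathcal U\setminus\{0\}$. The map $\psi\mapsto[r\varphi^2\psi\,dt]$ is injective on $\mathcal U$ and on $\mathcal Y$, again by Lemma \ref{res} and irreducibility. If $S=S_1$, it is also injective on $\mathcal U_2$. To see this, note that $\varphi^\sharp=v\varphi-6r\dot\varphi$ maps $\mathcal U_1$ onto $\mathcal U_2$, equivariantly up to a character, and that $r\varphi^2\varphi^\sharp\equiv5rv\varphi^3$. By Lemma \ref{res}, the kernel of the class map on $\Sym^2\mathcal U_1\otimes\mathcal U_1$ does not contain the summand $\Sym^3\mathcal U_1$. So it lies in the other irreducible summand, which contains no nonzero tensor $\varphi^2\otimes\psi$.

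Consider the point where $\nu=\varphi e$ and all other transverse variables vanish. There $dB^{(2)}=0$, so the quartic part of $\{B_i,B_j\}=0$ gives $\{B_i^{(3)},B_j^{(3)}\}=0$. In $\Lambda^2\mathcal H$ this reads
$$\sum_{W\in\{S_1,S_2,Y\}}\kappa_W\,\big|C(e,e,\cdot)|_W\big|^2\;[r\varphi^2\psi_1^Wdt]\wedge[r\varphi^2\psi_2^Wdt]=0,$$
where $\kappa_W\ne0$ and $\psi_1^W,\psi_2^W$ is a basis of solutions. For $W\neq0$ the wedge products are nonzero. They are independent, because $\tau$ has different eigenvalues on the three spaces. Since $C$ is real, $C(e,e,\cdot)=0$.

\emph{Quartic terms.} Now $\Omega_3$ has degree at most $1$ in the variables of $S$. So its normalization does not change the quartic terms of degree at least $3$ in these variables. Also $dB^{(3)}=0$ at the point $\nu=\varphi e$, and therefore $\{B_i^{(4)},B_j^{(4)}\}=0$ there.

Take for $e$ a critical point of $V$ on the unit sphere of $S$, and project this relation onto the eigenspace of $\tau$ containing $[\varphi^4dt]$. The different directions contribute as follows.
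\begin{itemize}
\item The derivatives of $B^{(4)}$ along $S\cap e^\perp$ vanish, by the choice of $e$.
\item The derivatives in $\theta$ vanish, since $C|_S=0$ at all points of $\Sigma$. So the pairs $(\theta,\eta)$ contribute nothing.
\item The derivatives in $z$ are multiples of $[\varphi^3dt]$. Those along $Y$ and along the other $S_j$ are multiples of $[\varphi^3\psi\,dt]$. All these classes lie in other eigenspaces of $\tau$, so these directions contribute nothing.
\end{itemize}
Only the plane $\mathcal Ue$ remains. By \eqref{twist}, $B^{(4)}$ restricts to this plane as
$$\varphi\longmapsto\Big[\Big(V(e)+\frac\ell{96}\big(1-(16\ell+3)r^4\big)\Big)\varphi^4\,dt\Big].$$
This is nonzero by Lemma \ref{res}. Its components are commuting binary quartics, so they are multiples of a single one. That quartic is a semi-invariant of $\mathcal G$, a contradiction.
\end{proof}

\subsection{Expansion in the normal directions}

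\begin{prop}\label{normal}
The subspace $Y$ is the same at all points of $\Sigma$. For $\Theta\in\Sigma$, $y\in Y$ and $z\in Z_\Theta$,
\begin{equation}\label{expansion}
V(r\Theta+y+z)=\tfrac12r^4+\tfrac38r^2|y|^2+V(y)+V(z).
\end{equation}
\end{prop}

\begin{proof}
Write $y=a\varphi_++b\varphi_-$. We use \eqref{euler} and Lemma \ref{beta} throughout.

We first apply $(*)$. The coupling of $Y$ and $Z$ in $\mathcal N$ gives a monomial $az\eta$ with coefficient $r^{-2}d\varphi_+$, a multiple of $e(-\frac14,\frac12)$. The terms of $C$ of shapes $z^3$, $yz^2$, $y^2z$ give monomials $z^3$, $az^2$, $abz$, with coefficients $e(\frac12,\frac12)$, $e(\frac34,\frac12)$, $e(\frac34,\frac34)$. None of these forms is exact or has the type of $dt$. So this coupling and these terms vanish.

The term $r^{-3}\langle A_z\eta,\eta\rangle dt$ of \eqref{cubic} is removed by \eqref{gauge} with
\begin{equation}\label{gen}
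G=\frac{v}{2r^2}\langle A_z\eta,\eta\rangle+\frac1{2r}\langle A_{p_z}\eta,\eta\rangle .
\end{equation}
What remains is $(r^{-3}\langle A_y\eta,\eta\rangle+rC(y))dt$. The coefficients of the monomials $a^2b$ and $ab^2$ are exact. The four polynomials $\langle A_a\eta,\eta\rangle$, $\langle A_b\eta,\eta\rangle$, $C(a)$, $C(b)$ have the coefficients
$$e(-\tfrac14,-\tfrac12),\qquad e(-\tfrac12,-\tfrac14),\qquad e(\tfrac54,\tfrac12),\qquad e(\tfrac12,\tfrac54).$$
These classes, together with $[\omega_1]$ and $[\omega_2]$, are independent. So the four polynomials commute. The bracket of the first two is a multiple of the squared norm of the $Y$ component of the second fundamental form at $(\eta,\eta)$. The bracket of the last two is a multiple of $\nabla C(a)\cdot\nabla C(b)$. By reality, $A_y=0$ and $C=0$. The derivative of a section of $Y$ thus stays in $Y$, and $Y$ is constant.

Now $B^{(3)}=0$, and the generator \eqref{gen} is quadratic in $\eta$. Hence, modulo $(\eta,p_z)$, the part of $B^{(4)}$ containing $z$ is that of $[V(y+z)\,dt]$. For $j\neq 1$, the quartic part of $\{B_1,B_j\}=0$ gives $p_z\cdot\partial_zB_j^{(4)}=0$ modulo $\eta$. So $(*)$ also applies to $V(y+z)\,dt$. Terms of shapes $yz^3$, $y^2z^2$, $y^3z$ give monomials $az^3$, $a^2z^2$, $a^2bz$, with coefficients $e(\frac12,\frac14)$, $e(\frac34,\frac14)$, $e(\frac34,\frac12)$. These are not exact and do not have the type of $dt$. So the terms vanish, which proves \eqref{expansion}.
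\end{proof}

\section{The two families}

We now assume that $\Sigma$ is a compact connected manifold of Darboux points with eigenvalues at most $1$, which near each of its points is the manifold of Proposition \ref{bott}. Let $X$ be its linear span. Define the symmetric trilinear map $T$ by $\nabla V(q)=2T(q,q,q)$. The operator $3T(\Theta,\Theta,\cdot)$ has eigenvalues $3,1,\frac38,0$ on $\R\Theta$, $T_\Theta\Sigma$, $Y$, $Z_\Theta$.

Below, $u$ is the velocity of a curve $\Theta(t)$ in $\Sigma$. A parallel section $z$ of $Z$ along this curve satisfies $\dot z=-A_zu$.

\subsection{The eikonal equation}

\begin{prop}\label{caseY}
If $Y\ne0$, then $V$ is the orthogonal sum of a multiple of an eikonal potential on $X\oplus Y$ and of a potential on the orthogonal complement.
\end{prop}

\begin{proof}
Fix $y\in Y\setminus\{0\}$, and put $\Lambda(q,q')=\langle T(q,q',y),y\rangle$ on $Y^\perp$. By \eqref{expansion}, $\Lambda(\Theta,\Theta)$ is a constant $c\neq0$, and $\Lambda(\Theta,z)=\Lambda(z,z')=0$. Differentiating along $\Sigma$ gives successively
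$$\Lambda(\Theta,u)=0,\qquad\Lambda(u,z)=0,\qquad\Lambda(u,u)=c|u|^2 .$$
So $Z_\Theta$ is the kernel of $\Lambda$, and it does not depend on $\Theta$. Thus $\Sigma$ is open in the unit sphere of $X=(Y\oplus Z)^\perp$, and \eqref{expansion} becomes
$$V(x+y+z)=\tfrac12|x|^4+\tfrac38|x|^2|y|^2+\tfrac1{32}\big(|y|^4+Q(y)\big)+V(z)$$
for some quartic form $Q$.

We have $\Omega_3=0$, and the quartic terms of degree at least $3$ in $(a,b)$ contain no other variable. At a point where only $a,b$ are nonzero, the part of degree $6$ of $\{B_i,B_j\}=0$ therefore shows that the components of $B^{(4)}(a,b)$ commute.

Let us compute them. If $a,b$ are scalars, \eqref{twist} with $\ell=\frac34$ gives
$$\frac{E^2}{2v^2}+\frac{y^4}{32}\equiv\frac5{128}(1-3r^4)y^4\equiv-\frac3{32}a^2b^2r^2 .$$
Here we used $\varphi_\pm^4=(1\mp v)/2$, $\varphi_+^2\varphi_-^2=r^2/2$ and \eqref{rec}. The coefficients of $a^3b$ and $ab^3$ are exact by Lemma \ref{beta}. For vectors $a,b$, the corresponding class is invariant under $O(Y)$, so it is determined modulo $|a\wedge b|^2$ by its values for $a\parallel b$. Hence, modulo $|a\wedge b|^2$,
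$$B^{(4)}(a,b)=\frac1{64}\big(Q(a)+Q(b)\big)[dt]+\frac3{32}\big(Q(a,a,b,b)-\langle a,b\rangle^2\big)[r^2dt],$$
where $Q$ also denotes the symmetric quadrilinear form.

The classes $[dt]$ and $[r^2dt]=-[\omega_2]$ are independent, and the differential of $|a\wedge b|^2$ vanishes for $a\parallel b$. Take the part of degree $5$ in $a$ of the bracket of the two components, and put $b=a$. We obtain
$$\nabla Q(a)\cdot\big(\tfrac12\nabla Q(a)-2|a|^2a\big)=0,\qquad\text{that is,}\qquad|\nabla Q|^2=16|y|^2Q .$$
For $F=2Q-|y|^4$, this is $|\nabla F|^2=16|y|^6$. On $X\oplus Y$, the potential $64V$ is then \eqref{eik}.
\end{proof}

\subsection{Isoparametric foliations}

A submanifold has \emph{constant principal curvatures} if the eigenvalues of $A_z$ are constant for every normal field $z$ which is parallel along a curve. We use the following results of Heintze, Olmos and Thorbergsson \cite{HOT} and of Terng \cite{Te}; see also \cite[Chapter 4]{BCO}.

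Let $\Sigma$ be a compact connected submanifold of the unit sphere of $X$ which spans $X$ and has constant principal curvatures. Transporting the points $r\Theta+z$ in parallel along curves of $\Sigma$ gives the leaves of an isoparametric foliation of $X$. A linear subspace $\mathfrak a$ through $d$, normal to $\Sigma$ at $d$, meets all leaves orthogonally, in the orbits of a finite reflection group $\mathcal W$. The orthogonal projection of a leaf to $\mathfrak a$ is the convex hull of the corresponding orbit.

\begin{prop}\label{caseZ}
If $Y=0$, then $V=V|_X+V|_{X^\perp}$, and $V|_X$ is a multiple of a Jordan potential or of an eikonal potential.
\end{prop}

\begin{proof}
By \eqref{expansion}, $T(\Theta,\Theta,z)=0$, and $T(\Theta,z,z')$ is orthogonal to $Z_\Theta$ and to $\Theta$. Differentiating $\langle T(\Theta,\Theta,z),z'\rangle=0$ along $\Sigma$ shows that $T(\Theta,z,z')$ is also orthogonal to $u$. So $T(\Theta,z,z')=0$. Differentiating the two vector identities, with $z,z'$ parallel, gives
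\begin{equation}\label{shape}
A_zu=6T(\Theta,z,u),\qquad T(z,z',u)=\tfrac16(A_zA_{z'}+A_{z'}A_z)u .
\end{equation}

A vector $w\perp X$ is a parallel section of $Z$ with $A_w=0$. Hence $T(\Theta,w,\cdot)=0$ for all $\Theta\in\Sigma$, and by linearity $T(X,X^\perp,\cdot)=0$. This is the required splitting. From now on we work in $X$.

By \eqref{shape} and the symmetry of $T$, the vector $T(z,z',z'')$ lies in $Z$. If $z,z',z''$ are parallel, its derivative is
$$-\tfrac16\sum A_zA_{z'}A_{z''}u,$$
summed over the six orderings. So it is parallel, and its shape operator is the symmetrized product. Put $z_1=z$ and $z_{j+2}=T(z,z,z_j)$. These fields are parallel and $A_{z_j}=A_z^j$. They satisfy a linear relation with constant coefficients. So $A_z$ is annihilated by a fixed nonzero polynomial, and its eigenvalues are constant. Thus $\Sigma$ has constant principal curvatures. Moreover $V(z)=\frac12\langle z_3,z\rangle$ is constant under parallel transport. By \eqref{expansion}, $V$ is constant on the leaves of the associated foliation.

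The orbit $\mathcal Wd$ spans $\mathfrak a$, since its convex hull is the projection of $\Sigma$. On $\mathfrak a$ we have $V(td+z)=\frac12t^4+V(z)$. If $td+z\in\mathcal Wd$, it is a Darboux point, so $t^3=t$. Therefore two points of the orbit are parallel or orthogonal. They give an orthonormal basis of $\mathfrak a$, and splitting off each basis vector yields
$$V|_{\mathfrak a}=\tfrac12(t_1^4+\dots+t_k^4).$$
The group $\mathcal W$ consists of signed permutations, is generated by reflections, and is transitive on the axes. After changing signs of the $t_i$, it is the symmetric group or the group of type $D_k$ or $B_k$.

If $k=1$, then $V=\frac12|q|^4$. If $k=2$, then $8V=3|q|^4+F$, where $F$ is constant on the leaves and $F|_{\mathfrak a}=\operatorname{Re}(t_1+it_2)^4$. Along $\mathfrak a$ the gradient of $F$ is tangent to $\mathfrak a$, so $|\nabla F|^2=16|q|^6$. In both cases $V$ is a multiple of \eqref{eik}.

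Let $k\ge3$. For the symmetric group, the foliation is the product of a fixed line and an irreducible foliation of rank $k-1$. In the other cases it is irreducible of rank $k$. Irreducible isoparametric foliations of rank at least $3$ are the orbit foliations of isotropy representations of symmetric spaces \cite{Th}. The same holds for those of type $A_2$ \cite{Ca}. The relevant symmetric spaces are those with root system $A_{k-1}$, $B_k$, $C_k$, $BC_k$ or $D_k$. In Cartan's list they belong to the groups
\begin{gather*}
SL_k(\R),\ SL_k(\C),\ SL_k(\mathbb H),\ E_{6(-26)};\qquad SO(k,l),\ SU(k,l),\ Sp(k,l);\\
Sp_{2k}(\R),\ SO_l(\C),\ SO^*(2l),\ Sp_{2k}(\C),\ E_{7(-25)};\qquad SL_4(\mathbb H)\text{ for }D_3 .
\end{gather*}
With the fixed line added for the first four, their isotropy representations are the spaces of Definition \ref{families}. The numbers $|t_i|$ are the singular values. So $V$ is a multiple of a Jordan potential.
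\end{proof}

\subsection{Necessity in Theorem \ref{main}}

Suppose that we have written $V$ as an orthogonal sum $V''+V'$, where $V''$ is of the required form (at first it is absent) and $V'$ is defined on a subspace $X'$. If $V'=0$, we are done. Otherwise choose $d$ maximizing $|V'|$ on the unit sphere of $X'$, and rescale $V$ so that $V(d)=1/2$.

Let $\Sigma$ be the component through $d$ of the set of maxima of $V'$ on this sphere. Its points are Darboux points of $V$ with eigenvalues at most $1$, the eigenvalues on $X'^\perp$ being $0$. Nearby Darboux points of $V$ lie in $X'$, because $\nabla V''(q)=2q$ has no small nonzero solution. By Proposition \ref{bott}, $\Sigma$ is a compact manifold as in the beginning of this section. Proposition \ref{caseY} or \ref{caseZ} splits off a further summand of the required form inside $X'$. Induction on $\dim X'$ finishes the proof. \qed

\section{Lax pairs of the integrable cases}

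For a polynomial vector field, the Zariski closure of a very general trajectory is a component of a common level set of the rational first integrals \cite{Bo}. It is therefore enough to prove the following property.
\begin{itemize}
\item[(I)] \emph{The Zariski closure of every trajectory is isotropic.}
\end{itemize}
This property passes to orthogonal sums and to invariant linear subspaces, and it holds for $V=0$. Since we may change the sign of $V$, we write the equations of motion as $q''=\nabla V$, with primes denoting time derivatives.

\subsection{A criterion}

Let $L$ be an $l\times l$ matrix polynomial in $\mu$, and let $\phi(L)$ be a polynomial in $L$ and $\mu^{\pm1}$. Write $\phi(L)_+$ for its polynomial part in $\mu$. Consider the system
\begin{equation}\label{aks}
L'=[\phi(L)_+,L],\qquad\Psi'=\phi(L)_+\big|_{\mu=0}\Psi .
\end{equation}

\begin{lem}\label{lax}
Let $q(t)$ be a trajectory of a homogeneous quartic potential. If its coordinates are algebraic over the field generated by the coefficients of a solution $L(t),\Psi(t)$ of \eqref{aks}, then its Zariski closure in phase space is isotropic.
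\end{lem}

\begin{proof}
We use the standard factorization method \cite{RS}. The systems \eqref{aks} define commuting polynomial vector fields $\partial_\phi$. Start at $(L_0,\Psi_0)$, and factor $g=\exp\phi(L_0)$ on the unit circle as $g=g_-^{-1}g_+$. Here $g_+$ is holomorphic inside, $g_-$ is holomorphic outside, and $g_-(\infty)=1$. The joint flow is
$$L=g_+L_0g_+^{-1},\qquad\Psi=g_+(0)\Psi_0 .$$

By the Cayley--Hamilton theorem, we need only the monomials $\mu^eL^j$ with $j<l$. Those with $e>0$ or $e<-j\deg L$ act trivially. Let $\phi_1,\dots,\phi_R$ be the others. The local orbit of the commuting fields is then also parametrized by factoring
$$g=1+\sum s_i\phi_i(L_0)$$
for small $s$, because the coordinates of $\log g$ on the $\phi_i$ are $s_i+O(s^2)$. This $g$ is a Laurent polynomial. So $g_+$ and $g_-^{-1}$ are polynomials in $\mu$ and $\mu^{-1}$ of bounded degree. They form an isolated solution of the polynomial equations $g_-^{-1}g_+=g$, and they depend algebraically on $s$.

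Thus the orbit is open in an algebraic variety, on which some of the $\partial_\phi$ form a commuting frame. Let $\mathcal Z$ be the Zariski closure of our solution. In this frame, the Pl\"ucker coordinates of the tangent space of $\mathcal Z$ are rational functions which are constant along the solution. So they are constant on $\mathcal Z$. Hence $\mathcal Z$ itself has a frame of commuting vector fields $\partial_i$ which commute with $d/dt$.

These fields lift to a finite cover of $\mathcal Z$ on which $q$ and $p$ are rational. Consider there the form $\alpha=2p\cdot dq-q\cdot dp$. By Euler's identity its Lie derivative along the flow is $dH$, which is zero. So the functions $\alpha(\partial_i)$ are constant along a dense trajectory, and they are constant. Therefore $d\alpha(\partial_i,\partial_j)=0$. Since $d\alpha=3\,dp\wedge dq$, the lemma follows.
\end{proof}

\subsection{Jordan potentials}

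After rescaling, the equation of motion is $q''=\{q,q,q\}$, where the braces denote the triple product. The Tits--Kantor--Koecher algebra $\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1$ has a grading element $J$. It contains two copies $q\mapsto q_\pm\in\mathfrak g_{\pm1}$ of the triple system, with $[[u_\pm,v_\mp],w_\pm]=\{u,v,w\}_\pm$. As in \cite{FWM}, put
$$L=\mu^2J+\mu(q_++q_-)+q_+'-q_-'-[q_+,q_-].$$
Then $L'=[(L/\mu)_+,L]$, as one sees by comparing powers of $\mu$ and components of the grading. Lemma \ref{lax}, in the adjoint representation, gives (I).

\subsection{Clifford potentials}

Let $V$ be \eqref{eik} divided by $64$, with $F$ given by \eqref{cliff}. We use matrix Schr\"odinger operators of two known kinds: those with energy dependent potentials \cite{AF}, and those of the multicomponent Hirota--Satsuma system \cite{TW}. The relation between the latter system and planar quartic potentials is due to \cite{BEF}.

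We work in the complex Clifford algebra on anticommuting involutions $P_1,\dots,P_m$, $E_0,\dots,E_{n_1}$, taken in its regular representation. The $P_i$ also act on $y$. Write $A\circ B=AB+BA$, and put
$$\hat x=\sum_{j\ge1}x_jE_j,\qquad\rho=|y|^2,\qquad\Pi=\sum\langle P_iy,y\rangle P_i,\qquad N=\rho+\Pi .$$
The equations of motion are
\begin{equation}\label{motion}
x''=\big(2|x|^2+\tfrac34\rho\big)x,\qquad y''=Wy,\qquad
W=\begin{cases}\frac34|x|^2+\frac18(\rho+\Pi)&\text{for the sign }+,\\[2pt]\frac34|x|^2+\frac18(2\rho-\Pi)&\text{for the sign }-.\end{cases}
\end{equation}
The element $K_0=\sum_{i<j}\langle y',P_iP_jy\rangle P_iP_j$ is constant. Let $N(\cdot,\cdot)$ be the polar form of $N$. The Clifford relations give $2N(y,Wy)=W\circ N$ and $4N(y',Wy)=W\circ N'-2[W,K_0]$. Hence
\begin{equation}\label{source}
N'''=(W\circ N)'+W\circ N'-2[W,K_0].
\end{equation}

Now let $U,\beta,K$ be polynomials in $\mu$, and put
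$$M=\begin{pmatrix}0&1\\U&0\end{pmatrix},\qquad L=\begin{pmatrix}K-\frac12\beta'&\beta\\\frac12(U\circ\beta-\beta'')&K+\frac12\beta'\end{pmatrix}.$$
The equation $L'=[M,L]$ is equivalent to
\begin{equation}\label{lenard}
2K'=[U,\beta],\qquad\beta'''=(U\circ\beta)'+U\circ\beta'-2[U,K].
\end{equation}

\medskip\noindent\textbf{The sign $+$.} Take
$$U=\mu^2+\mu\hat x+W,\qquad\beta=\mu^2-\tfrac12\mu\hat x-\tfrac1{16}N,\qquad K=-\tfrac1{16}\big(K_0+[\hat x,\hat x']\big).$$
Then $K$ is constant and $[U,\beta]=0$. In the second equation of \eqref{lenard}, the terms in $\mu^3$ and $\mu^2$ cancel, and the constant term is \eqref{source}. Since $[\hat x,[\hat x,\hat x']]=4|x|^2\hat x'-2(|x|^2)'\hat x$, the coefficient of $\mu$ reads
$$-\tfrac12\hat x'''=-\big((|x|^2+\tfrac38\rho)\hat x\big)' .$$
This follows from \eqref{motion}, so \eqref{lenard} holds.

Apply the gauge transformation $\left(\begin{smallmatrix}1&0\\-\mu-\hat x/2&1\end{smallmatrix}\right)$, and keep the names $L,M$. With $w=W-\frac14|x|^2-\frac12\hat x'$, we obtain
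$$M=\begin{pmatrix}\mu+\frac12\hat x&1\\w&-\mu-\frac12\hat x\end{pmatrix},\qquad L=\mu^2\begin{pmatrix}\mu&1\\w&-\mu\end{pmatrix}+O(\mu).$$
Three entries of $L$ are immediate, and the lower left one follows from the upper left entry of the Lax equation. So
$$M-\phi(L)_+=\operatorname{diag}(\tfrac12\hat x,-\tfrac12\hat x)\qquad\text{for }\phi(L)=L/\mu^2 .$$
In this case we define $g(t)$ by $g'=\frac12\hat xg$ and $g(0)=1$.

\medskip\noindent\textbf{The sign $-$.} Define $g(t)$ by $g'=\frac i2g\hat xE_0$ and $g(0)=1$, and put $R=gE_0g^{-1}$. Then $R^2=1$, $R$ anticommutes with the $P_i$, and
$$R'=ig\hat xg^{-1},\qquad R''=ig\hat x'g^{-1}+|x|^2R .$$
Differentiating once more and using \eqref{motion} gives
\begin{equation}\label{R3}
R'''=\big(3|x|^2+\tfrac34\rho\big)R'+\tfrac32(|x|^2)'R .
\end{equation}
Take
$$U=\mu R+W,\qquad\beta=\mu R-\tfrac18N,\qquad K=-\tfrac18K_0 .$$
Again $K$ is constant and $[U,\beta]=0$. In the second equation of \eqref{lenard}, the term in $\mu^2$ vanishes, the coefficient of $\mu$ is \eqref{R3}, and the constant term is \eqref{source}.

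Put $\mu=\xi^2$ and conjugate by $\operatorname{diag}(1,\xi)$. Then
$$L=\xi^3\begin{pmatrix}0&R\\1&0\end{pmatrix}-\frac{\xi^2}2\begin{pmatrix}R'&0\\0&-R'\end{pmatrix}+O(\xi),\qquad
\frac{L^3}{\mu^4}=\xi\begin{pmatrix}0&1\\R&0\end{pmatrix}+\frac12RR'+O(\xi^{-1}).$$
Return to the original basis and take $\phi(L)=L^3/\mu^4$. We find that $M-\phi(L)_+$ is independent of $\mu$ and lower triangular. Its diagonal blocks are $\frac12R'R=g'g^{-1}$.

\medskip\noindent\textbf{Recovering the trajectory.} For both signs, $M-\phi(L)_+$ is independent of $\mu$ and lower triangular, with upper left block $g'g^{-1}$. Let $\Xi$ solve $\Xi'=(M-\phi(L)_+)\Xi$ with $\Xi(0)=1$. It is lower triangular, with upper left block $g$.

Let $\psi_1,\psi_2$ solve $\psi''=W\psi$ in the algebra generated by the $P_i$, with initial data $(1,0)$ and $(0,1)$. They form the top row of a solution $\Psi$ of $\Psi'=M|_{\mu=0}\Psi$. The pair $(\Xi^{-1}L\Xi,\Xi^{-1}\Psi)$ solves \eqref{aks}, and the top row of $\Xi^{-1}\Psi$ is $(g^{-1}\psi_1,g^{-1}\psi_2)$.

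The Clifford algebra is, as a vector space, the tensor product of the algebras generated by the $E_j$ and by the $P_i$. So $g^{-1}\psi_1$ determines $g^{-1}$ up to a scalar. We have $\det g=1$, because $g^{-1}g'$ is traceless, and this leaves finitely many values for the scalar. Hence $g,\psi_1,\psi_2$ are algebraic over the coefficients of this solution of \eqref{aks}. So are $x$, which is read from $g$ and $g'$, and $y=\psi_1y(0)+\psi_2y'(0)$. Lemma \ref{lax} gives (I).

\subsection{Sufficiency in Theorem \ref{main}}

By a theorem of Tkachev \cite{Tk}, a quartic form with $|\nabla F|^2=16|y|^6$ is one of the following:
\begin{itemize}
\item $\pm|y|^4$;
\item $\pm\operatorname{Re}(|y_1|+i|y_2|)^4$, for an orthogonal splitting $y=y_1+y_2$;
\item the Cartan--M\"unzner polynomial of an isoparametric hypersurface with four principal curvatures.
\end{itemize}
The first two are Clifford quartics with $m=0$ and $m=1$. By the classification completed by Chi \cite{Chi}, the third is also a Clifford quartic, with two exceptions. These are
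$$F=\pm\Big(8\sum_{j=1}^5|\mathrm{Pf}_j\,y|^2-|y|^4\Big)\quad\text{on }\Lambda^2\R^5\text{ and on }\Lambda^2\C^5,$$
where the $\mathrm{Pf}_j$ are the Pfaffians of order four and $|y|^2=\sum_{i<j}|y_{ij}|^2$.

The half-spin representation $\Lambda^{\rm even}\C^5=\R^{32}$ of $\operatorname{Spin}(10)$ carries a Clifford system with $m=10$. Its quadratic forms restrict to $\Lambda^2\C^5$ as twice the real and imaginary parts of the five Pfaffians. So both exceptions are restrictions of a Clifford quartic $\tilde F$ to a subspace. On this subspace $|\nabla\tilde F|=|\nabla F|$, because both forms solve the eikonal equation. Hence $\nabla\tilde F$ is tangent to it. The exceptional systems are therefore invariant subsystems of those of section 4.3, and they inherit (I).

All Jordan and eikonal potentials thus satisfy (I), and so do their orthogonal sums. This completes the proof of Theorem \ref{main}. \qed

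\section{Conclusion}

For real quartic forms, the conditions obtained along a single manifold of maxima decide integrability. Apart from Proposition \ref{bott}, only the terms of degree at most four of the normal form were needed.

Some questions remain. Theorem \ref{main} bounds the Liouville integrable cases from above, but our converse gives only noncommutative integrability. We have not proved that each potential on the list has $n$ commuting rational integrals. We have also not determined which terms of lower degree can be added to these potentials. The reality of $V$ is used to find small eigenvalues, to conclude from sums of squares, and in section 3.2, so complex quartics need other arguments.

Finally, the eikonal equation arises in section 3.1 with no reference to the classification of isoparametric hypersurfaces, while section 4.4 depends on that classification. A Lax pair built from the eikonal equation alone would remove this dependence, and it might give a new approach to the classification itself.

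\end{document}
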